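\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\vol}{{\rm vol}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}

\title[Minkowski's constant for Riemannian tori]{Minkowski's constant for the length product on Riemannian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for all large $m$ a Riemannian $m$-torus of unit volume carries $m$ homologically independent closed geodesics with length product at most $2^m/b_m$, the constant of Minkowski's second theorem, where $b_m$ is the volume of the Euclidean unit ball.
\end{abstract}

\maketitle

This note shows that in high dimensions Minkowski's second theorem passes from flat tori to all Riemannian tori with no loss in the constant. We write $b_m$ for the volume of the unit ball of $\R^m$.

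\begin{theorem}\label{th:tori}
There is an integer $m_0$ such that every Riemannian torus $(\T^m,g)$ of dimension $m\geq m_0$ carries closed geodesics $\gamma_1,\ldots,\gamma_m$ which induce a basis of $H_1(\T^m;\R)$ and satisfy
$$
\prod_{i=1}^m\ell_g(\gamma_i)\leq\frac{2^m}{b_m}\cdot\vol(\T^m,g).
$$
In all dimensions the same inequality holds up to a universal factor.
\end{theorem}

Balacheff and Karam \cite{BK16} obtained the constant $m^m$. Avvakumov, Balitskiy, Hubard and Karasev \cite[Theorem 1.18]{ABHK} lowered it to $m!$, which to our knowledge was the best constant even for the systolic inequality on tori, see \cite{Gro83,Gut10,Nak13,Nab22}. In comparison $2^m/b_m\sim\sqrt{\pi m}\,(2m/\pi e)^{m/2}$. This is the sharp constant for flat Finsler tori, see \cite{BKP21}. By the Minkowski--Hlawka theorem no constant below $2/b_m$ works for flat Riemannian tori, so the factor $m^{m/2}$ cannot be improved.

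For a non-zero class $\zeta\in H^1(M;\R)$ on a closed Riemannian manifold, let $L(\zeta)$ be the least length of a closed curve on which $\zeta$ does not vanish. Theorem \ref{th:tori} is a consequence of the following one.

\begin{theorem}\label{th:cup}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\geq m_0$. If $\zeta_1,\ldots,\zeta_m\in H^1(M;\R)$ have non-zero cup product, then
$$
\prod_{i=1}^m L(\zeta_i)\leq\frac{2^m}{b_m}\cdot\vol(M,g).
$$
In all dimensions the same inequality holds up to a universal factor.
\end{theorem}

The value of $m_0$ given by the proof is very large. We do not obtain Minkowski's exact constant below it, and we do not determine the best Riemannian constant. The bounds of \cite{BK16,ABHK} also hold with $\Z_2$-coefficients. Theorem \ref{th:cup} does not, as the round $\R P^m$ shows.

As in \cite{Gut10,BK16}, which follow Schoen and Yau \cite{SY79}, we descend through hypersurfaces dual to the classes $\zeta_i$. What we carry from one dimension to the next is a weighted Sobolev inequality, and this step loses nothing. It combines Knothe's transport \cite{Kno57}, used as in Gromov's proof of the isoperimetric inequality \cite{Gro86}, with a barycentric construction in the spirit of \cite{BCG95}. We also borrow exponential cutoffs from the theory of random partitions \cite{LS93} and Gross's idea of a varying exponent \cite{Gros75}. In dimension two, Chodosh and Vikman \cite{CV26} proved sharp bounds for areas of balls by averaging against an auxiliary measure given by uniformization. Our weights play a similar role.\\

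To obtain Theorem \ref{th:tori}, let $\gamma_k$ be a shortest closed curve whose real homology class is not in the span of $[\gamma_1],\ldots,[\gamma_{k-1}]$. It is a closed geodesic. The dual basis $(\zeta_k)$ has non-zero cup product. Moreover $L(\zeta_k)=\ell_g(\gamma_k)$, because $\zeta_k$ vanishes on all curves shorter than $\gamma_k$.\\

We turn to Theorem \ref{th:cup}. The classes vanishing on all closed curves shorter than $L(\zeta_i)$ form a rational subspace containing $\zeta_i$. After perturbing and rescaling inside it, we may assume that $\zeta_i=[dh_i]$ for a smooth map $h_i:M\to\R/\Z$. Put $r_i=L(\zeta_i)/2$, order the classes so that $r_1\leq\ldots\leq r_m$, and set
$$
k(s)=\#\{i\mid r_i<s\},\qquad V_n(s)=b_n\prod_{i=1}^n\min(s,r_i).
$$
We have to prove that $\vol\,M\geq V_m(r_m)$. All balls $B(y,s)$ are open balls of $M$. A loop in such a ball is homologous to a sum of loops shorter than $2s$. So $h_i$ lifts to a real function on every ball of radius at most $r_i$.

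Our hypersurfaces will be integral currents. We write $\|T\|$ for the mass measure of such a current $T$. We write $\nabla f$ for the gradient of a Lipschitz function along $T$, which exists $\|T\|$-almost everywhere. We need the following facts on slices \cite[3.2.22 and \S4.3]{Fed69}. Let $T$ be an integral $n$-cycle and let $u:M\to\R/\Z$ be Lipschitz. For almost every $z$ the slice $T_z$ is an integral $(n-1)$-cycle in $u^{-1}(z)$, and almost everywhere on it $\nabla u\neq0$ and its tangent space is the orthogonal complement of $\nabla u$ in that of $T$. Furthermore, for Borel functions $\phi\geq0$ and smooth forms $\xi$,
$$
\iint\phi\,d\|T_z\|\,dz=\int\phi\,|\nabla u|\,d\|T\|,\qquad \int T_z(\xi)\,dz=T(du\wedge\xi).
$$

Call an integral $n$-cycle $T$ {\it essential} if $T(dh_1\wedge\ldots\wedge dh_n)\neq0$. Thus $M$ itself is essential. A {\it density} on $T$ is a Borel function $q\geq0$ with $\int q\,d\|T\|\leq1$. A {\it weight} is a probability measure $\nu=w\|T\|$. We say that $\nu$ satisfies $I(\sigma,\kappa,N,A;s)$, where $\kappa\geq0$, if
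$$
\sigma\int|\nabla f|\,d\nu+\kappa\int f\,d\nu\geq N\int f\,(Aq)^{1/N}d\nu
$$
for every density $q$ and every Lipschitz $f\geq0$ supported in a ball of radius $s\in(0,\infty]$. In such an inequality one may increase $\sigma$ and $\kappa$, decrease $A$ and $s$, or replace $(\sigma,\kappa,A)$ by $(\theta\sigma,\theta\kappa,\theta^NA)$. Since $N(x^{1/N}-1)$ is non-increasing in $N$, one may also increase $\kappa$ and $N$ by the same amount.

We define {\it good} weights on essential $n$-cycles by induction on $n$. An inequality is said to {\it hold in dimension $n$} if all good weights on all essential $n$-cycles of $M$ satisfy it. For $n=0$ every weight is good. For a continuous non-decreasing function $A>0$ on $(0,\infty)$ put
$$
A^+(\sigma)=\int_{-\sigma}^{\sigma}A\big(\sqrt{\sigma^2-t^2}\big)\,dt .
$$
A weight on an essential $n$-cycle is good if, whenever $I(\sigma,\kappa,N,A(\sigma);s)$ holds in dimension $n-1$ for all $\sigma>0$, this weight satisfies $I(\sigma,\kappa,N+1,A^+(\sigma);\min(s,r_n))$ for all $\sigma>0$.

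By iteration, if $I(\sigma,\kappa,N,A(\sigma);\infty)$ holds in dimension $k$ for all $\sigma$, then for $d\geq1$
\begin{equation}\label{eq:up}
I\Big(\sigma,\ \kappa,\ N+d,\ \int_{t\in\R^d,\,|t|<\sigma}A\big(\sqrt{\sigma^2-|t|^2}\big)\,dt\,;\ r_{k+1}\Big)\quad\text{holds in dimension }k+d.
\end{equation}
Densities on integral $0$-cycles are at most $1$, so $I(\sigma,N,N,1;\infty)$ holds in dimension $0$ for every $N>0$. Letting $N\to0$ in \eqref{eq:up}, we see that $I(\sigma,0,n,b_n\sigma^n;r_1)$ holds in dimension $n$. This is a weighted form of the sharp Euclidean isoperimetric inequality. The first lemma says that these statements are not empty.

\begin{lemma}\label{lem:good}
Every essential cycle carries a good weight.
\end{lemma}

\begin{proof}
Let $T$ be an essential $n$-cycle with $n\geq1$, and assume the lemma in dimension $n-1$. Take finitely many of the inequalities required of a good weight, indexed by $j$, with test functions $f_j$ and bounded densities $q_j$. Put
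$$
X=\sum_j\Big[\sigma_j|\nabla f_j|+\kappa_jf_j-(N_j+1)f_j\big(A_j^+(\sigma_j)\,q_j\big)^{1/(N_j+1)}\Big].
$$
We claim that $\operatorname{ess\,sup}X\geq0$.

This implies the lemma. Indeed the functions $X$ form a convex cone in $L^\infty(\|T\|)$. By the Hahn--Banach theorem some positive functional $\nu$ with $\nu(1)=1$ is non-negative on this cone. One of the required inequalities is $I(1,1,n+1,b_n;r_1)$. Testing it on a partition of unity with $q={\bf 1}_E/\|T\|(E)$ gives $\nu({\bf 1}_E)\leq C\,\|T\|(E)^{1/(n+1)}$. So $\nu$ is a weight, and monotone convergence takes care of unbounded densities.

To prove the claim, we may assume that $q_j=0$ wherever $f_j=0$. Let $H_j$ be a smooth real function on $M$ which lifts $h_n$ near the support of $f_j$. The function $\varphi_j(t)=A_j\big((\sigma_j^2-t^2)^{1/2}\big)/A_j^+(\sigma_j)$ is a positive continuous probability density on $(-\sigma_j,\sigma_j)$. Given $v\in C(M)$, define non-decreasing functions $D_j:\R\to[0,1]$ and $t_j:\R\to[-\sigma_j,\sigma_j]$ by
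$$
D_j(z)=\int_{\{H_j+v\leq z\}}q_j\,d\|T\|=\int_{-\sigma_j}^{t_j(z)}\varphi_j(t)\,dt .
$$
Fix $\eps>0$. For each $x$ there is a unique number $\tilde v(x)$ such that
\begin{equation}\label{eq:bar}
\eps\,\tilde v(x)+\sum_jf_j(x)\,\tau_j(x)=0
\end{equation}
for some $\tau_j(x)$ between the left and right limits of $t_j$ at $H_j(x)+\tilde v(x)$.

The function $\tilde v$ is bounded independently of $v$. If $\tilde v(x')-\tilde v(x)>\max_j|H_j(x')-H_j(x)|$, then $\tau_j(x')\geq\tau_j(x)$ for all $j$, and so $\eps(\tilde v(x')-\tilde v(x))\leq\sum\sigma_j|f_j(x')-f_j(x)|$. Hence the Lipschitz constant of $\tilde v$ is also bounded independently of $v$. If $v$ changes by at most $\lambda$, the new $t_j(z)$ lies between the old $t_j(z\pm\lambda)$, so $\tilde v$ changes by at most $\lambda$. Schauder's theorem now gives a Lipschitz function $v$ with $\tilde v=v$.

Slice $T$ by $u=h_n+v$. As $du-dh_n$ is exact and $\partial T=0$, the slice $T_z$ is essential for a set of $z$ of positive measure. We choose $z$ in this set and outside a null set. By the coarea formula we can arrange two things. First, at $\|T_z\|$-almost every point, $v$ and the $f_j$ are differentiable along $T$ and $X\leq\operatorname{ess\,sup}X$. Second, at every lift $z'\in\R$ of $z$, the functions $D_j$ and $t_j$ are differentiable and
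\begin{equation}\label{eq:coarea}
\int_{S}\frac{q_j}{|\nabla u|}\,d\|T_z\|\leq D_j'(z'),\qquad\text{where } S=\{H_j+v=z'\}.
\end{equation}
We can therefore differentiate \eqref{eq:bar} along $T$ at almost every point of $T_z$. Indices with $f_j(x)=0$ do not contribute, since then $\nabla f_j(x)=0$. With $t_j$ and $t_j'$ evaluated at $H_j+v$, the result is $(\eps+\sum f_jt_j')\nabla u=\eps\nabla h_n-\sum t_j\nabla f_j$. Setting $e=\nabla u/|\nabla u|$, we get
\begin{equation}\label{eq:normal}
\sum_jf_jt_j'\,|\nabla u|\leq\eps\max|dh_n|+\sum_j|t_j|\,|\partial_ef_j| .
\end{equation}

Let $\nu'$ be a good weight on $T_z$, and let $\nabla'$ be the gradient along $T_z$. Fix $j$ and $z'$, and put $\sigma'=(\sigma_j^2-t_j(z')^2)^{1/2}$. Then
\begin{equation}\label{eq:slice}
\int_S\Big[\sigma'|\nabla'f_j|+\kappa_jf_j+f_jt_j'|\nabla u|-(N_j+1)f_j\big(A_j^+(\sigma_j)q_j\big)^{1/(N_j+1)}\Big]d\nu'\geq0 .
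\end{equation}
If $D_j'(z')=0$ this is clear, because $q_j$ vanishes $\nu'$-almost everywhere on $S$. Otherwise $\sigma'>0$ and $D_j'=\varphi_j(t_j)t_j'$. By \eqref{eq:coarea}, $q'={\bf 1}_S\,q_j/(|\nabla u|D_j')$ is a density on $T_z$. Apply $I(\sigma',\kappa_j,N_j,A_j(\sigma');s_j)$ to $q'$ and to the function $f_j\cdot(1-2|H_j+v-z'|)_+$, which equals $f_j{\bf 1}_S$ on $T_z$. This gives \eqref{eq:slice}, since on $S$ the arithmetic-geometric mean inequality yields
$$
N_j\big(A_j(\sigma')q'\big)^{1/N_j}+t_j'|\nabla u|\geq(N_j+1)\big(A_j^+(\sigma_j)q_j\big)^{1/(N_j+1)} .
$$
Now sum \eqref{eq:slice} over $j$ and $z'$, and use \eqref{eq:normal} and $\sigma'|\nabla'f_j|+|t_j||\partial_ef_j|\leq\sigma_j|\nabla f_j|$. We obtain $0\leq\operatorname{ess\,sup}X+\eps\max|dh_n|$. As $\eps$ is arbitrary, the claim follows.
\end{proof}

To use \eqref{eq:up} beyond the radius $r_1$, we need inequalities with no restriction on the support. In small dimensions a partition of unity is enough.

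\begin{lemma}\label{lem:part}
Let $1\leq k\leq m$, $0<\eps\leq1/8$ and $\delta,\sigma>0$. The following holds in dimension $k$:
$$
I\Big(\sigma,\ 100k^2\delta\log(1/\eps),\ k,\ (1-\eps)^{2k^2}b_k\prod_{i\leq k}\min(\sigma,\delta r_i)\,;\ \infty\Big).
$$
\end{lemma}

\begin{proof}
We argue by induction and may assume $\sigma\leq\delta r_k$. Since $\min(\theta\sigma,\delta r_i)\geq\theta\min(\sigma,\delta r_i)$ for $\theta\leq1$, formula \eqref{eq:up} gives $I(\sigma,\kappa,k,A;r_k)$ with
$$
\kappa=100(k-1)^2\delta\log(1/\eps),\qquad A=(1-\eps)^{2(k-1)^2}b_k\prod_{i\leq k}\min(\sigma,\delta r_i).
$$
For $k=1$ this is the inequality $I(\sigma,0,1,2\sigma;r_1)$ found above.

Given a density $q$, put $\beta=q\|T\|$ and $\rho_j=4^{-j}r_k$. For $j\geq0$ let
$$
E_j=\{x\mid\beta(B(x,\rho_j))\leq\eps^{kj},\ \ \beta(B(x,\rho_{j+1}))>\eps^{k(j+1)}\}.
$$
These sets cover $\beta$-almost every point, because $\beta$ has positive $k$-dimensional density $\beta$-almost everywhere. Fix $j$ and set
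$$
\lambda_j=\frac{12k(j+1)\log(1/\eps)}{\rho_j},\quad \phi_y=\big(e^{\lambda_j(\rho_j/2-d_g(\cdot,y))}-1\big)_+,\quad v=\int\phi_y\,d\beta(y),\quad K_y=\frac{\phi_y}{1+v}.
$$
From $|\nabla\phi_y|\leq\lambda_j(1+\phi_y)$ we get $\int|\nabla K_y|\,d\beta(y)\leq2\lambda_j$. The function $\int K_y\,d\beta(y)$ is at most $1$. It is at least $1-\eps$ on $E_j$, where $v\geq1/\eps$. Finally $\eps^{-kj}q\,{\bf 1}_{E_j\cap B(y,\rho_j/2)}$ is a density. Test $I(\sigma,\kappa,k,A;r_k)$ on this density and on $fK_y$, and integrate in $y$:
$$
(1-\eps)\,k\int_{E_j}f(Aq)^{1/k}d\nu\leq\eps^j\Big(\sigma\int|\nabla f|\,d\nu+(\kappa+2\sigma\lambda_j)\int f\,d\nu\Big).
$$
It remains to sum over $j$, multiply by $1-\eps$ and note that $\sum2\sigma\lambda_j\eps^j\leq96k\delta\log(1/\eps)$.
\end{proof}

If $w$ were constant, we could now integrate our inequalities along concentric balls. The next lemma replaces this argument for a general weight. Its proof uses sets $\{x\mid d_g(x,y)<R(x)\}$, where the function $R$ minimizes a suitable functional.

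\begin{lemma}\label{lem:radius}
Let $\nu=w\|T\|$ be a weight, $N\geq8$, $0\leq s_0<\ldots<s_l=r$ and $I_i=[s_{i-1},s_i]$. Suppose that continuous functions $a,\kappa\geq0$ are given on each $I_i$ separately, with $\int_{I_i}\kappa\leq N$ for $i\geq2$. Assume that
\begin{equation}\label{eq:hyp}
\int|\nabla f|\,d\nu\geq\int f\,\big(Na(R)\,q^{1/N}-\kappa(R)\big)\,d\nu
\end{equation}
for every $i$, every continuous $R:M\to I_i$, every density $q$ and every Lipschitz $f\geq0$ supported in a ball of radius $s_i$.

Let $F\geq0$ be a Lipschitz function such that $\mu=F\nu$ is a probability measure. Let $\delta:M\to I_1$ be $1$-Lipschitz, and let $\mu_0>0$ satisfy $\mu(B(y,r-\delta(y)))\leq\mu_0$ for all $y$. Then
$$
N\mu_0^{1/N}+3^{1/N}r\int|\nabla F|\,d\nu\ \geq\ N\int(Fw)^{1/N}\Big(\int_{\delta(x)}^ra(t)\,\omega(t)\,dt\Big)d\mu(x),
$$
where $\log\omega(t)=-\frac{N+1}{N^2}\big(\int_t^r\kappa+8\,\#\{i\mid t<s_i<r\}\big)$.
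\end{lemma}

\begin{proof}
Fix a bounded Borel function $0\leq W\leq Fw$, then a small $\eps>0$ and a finite $\eps$-net $Y\subset M$, and last a much smaller $\eta>0$. Constants $C$ will not depend on $\eta$. Put $\alpha=N/(N+1)$ and $d_y=d_g(\cdot,y)+\delta(y)+\eps$ for $y\in Y$.

Let $\psi=1$ on $I_1$. On $I_i$ with $i\geq2$, let $\psi$ increase smoothly from $0$ at $s_{i-1}$ to $1$ at $s_{i-1}+\eps$ and then stay equal to $1$. Integrating piece by piece, define continuous functions on $[s_0,r]$ by
$$
\Omega(t)=\exp\Big(-\frac1N\int_t^r(\kappa+8\psi')\Big),\qquad Z(t)=\int_{s_0}^t\Omega,\qquad G(t)=N\int_{s_0}^ta\,\psi\,\Omega^{1+1/N}.
$$
Let $\chi(\eta t)$ equal $0$ for $t\leq0$, $3t^2-2t^3$ for $0\leq t\leq1$ and $1$ for $t\geq1$, so that $\chi-\chi^2\leq\eta\chi'$. For a vector $p$, let $\Gamma(p)=|p|^2/2$ if $|p|\leq1$ and $\Gamma(p)=|p|-1/2$ otherwise. This convex $C^1$ function satisfies
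\begin{equation}\label{eq:Gamma}
\langle\Gamma'(p),p\rangle-\Gamma(p)\leq\tfrac12,\qquad 1+\langle\Gamma'(p),p-p_0\rangle\geq\max\big(|p-p_0|,\tfrac34\big)\quad\text{if }|p_0|\leq1.
\end{equation}
Indeed, for $|p|\leq1$ the left side of the second inequality is at least $\frac12(1+|p-p_0|^2)$ and at least $1+|p|^2-|p|$. For $|p|>1$ it exceeds its value at $p/|p|$ by $|p|-1$.

\smallskip
{\it The functional.} Fix $i$. Let $\mathcal R$ be the set of functions $R:M\to I_i$ such that $Z\circ R$ is $\Omega(s_i)$-Lipschitz. They satisfy $\Omega(R)|\nabla R|\leq1$, and also $|\nabla R|\leq e^{1+8/N}<8$ if $i\geq2$. For $R\in\mathcal R$ and $c\in[0,\infty)^Y$ write $|c|=\sum c_y$, $\chi_y=\chi(R-d_y)$, $\chi_y'=\chi'(R-d_y)$ and
$$
v=\eta+\sum c_y\chi_y,\qquad \xi=\sum c_y\chi_y',\qquad \vartheta=\frac{v^\alpha}{\Omega(R)},\qquad P=(N+1)\,\frac v\vartheta\,\Big(1+\frac{\Gamma(\nabla R)}N\Big).
$$
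Let $\mathcal L(R)=\max_c\big(\int P\,d\mu-|c|\big)$. At a maximizer we have
\begin{equation}\label{eq:KT}
\int\frac{\chi_y}\vartheta\Big(1+\frac{\Gamma(\nabla R)}N\Big)d\mu\leq1,\qquad\text{with equality if }c_y>0 .
\end{equation}
Summing against $c_y$ gives $|c|\leq(1+1/N)(1+|c|)^{1/(N+1)}$. Hence $|c|\leq2$ and $v/\vartheta\leq3^{1/N}$. Now consider
$$
\mathcal E(R)=(1+\eps)\mathcal L(R)+3^{1/N}\int R\,|\nabla F|\,d\nu+\eps\int R\,d\mu-\int W^{1/N}G(R)\,d\mu .
$$
The set $\mathcal R$ is compact for uniform convergence. Along a convergent sequence the gradients converge weakly in $L^2(\mu)$, as one sees on the $C^1$ submanifolds which carry $T$. Since $\Gamma$ is convex, $\mathcal E$ is lower semicontinuous. Let $R$ be a minimizer, let $c$ be a maximizer for $R$, and put $U=\{R>s_{i-1}\}$.

\smallskip
{\it First variation.} For small $t>0$ define $R_t$ by $Z(R_t)=\max\big(Z(R)-tv^\alpha,Z(s_{i-1})\big)$. The gradient in $M$ of $Z(R)-tv^\alpha$ is a convex combination of that of $Z(R)$ and of $\Omega(R)$ times those of the $d_y$. So $R_t\in\mathcal R$. Along a sequence $t\to0$, maximizers for $R_t$ converge to a maximizer for $R$. By strict concavity all maximizers for $R$ give the same $v$, hence the same $\nabla v$, almost everywhere for $\mu$. Since $|\nabla F|\nu\ll\mu$, nothing changes if from now on $c$ denotes this limit.

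Put $p=\nabla R$ and $\lambda=(\Omega'/\Omega)(R)$. On $U$ the derivatives at $t=0$ for fixed $c$ are
$$
\dot R=-\vartheta,\qquad \dot p=-\alpha\frac\vartheta v\nabla v+\lambda\vartheta p,\qquad \frac d{dt}\Big(\frac v\vartheta\Big)=-\frac\xi{N+1}-\lambda v .
$$
Using $\nabla v=\sum c_y\chi_y'(p-\nabla d_y)$ and \eqref{eq:Gamma}, we find
\begin{equation}\label{eq:Pdot}
\begin{split}
-\dot P&=\Big(1+\frac{\Gamma(p)}N\Big)\xi+\langle\Gamma'(p),\nabla v\rangle+(N+1)\lambda v\Big(1-\frac{\langle\Gamma'(p),p\rangle-\Gamma(p)}N\Big)\\
&\geq\sum c_y\chi_y'\max\big(|p-\nabla d_y|,\tfrac34\big)+(\kappa+8\psi')(R)\,v .
\end{split}
\end{equation}
The difference quotients of $P$ are bounded above, because $P$ does not increase where $R_t=s_{i-1}$. So Fatou's lemma and the minimality of $R$ give
\begin{equation}\label{eq:first}
\eps\int_U\vartheta\,d\mu-(1+\eps)\int_U\dot P\,d\mu+3^{1/N}\int_U\vartheta|\nabla F|\,d\nu\leq\int_U\vartheta\,W^{1/N}G'(R)\,d\mu .
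\end{equation}

\smallskip
{\it Use of the hypothesis.} The function $f_y=F\psi(R)\chi_y$ is supported in $B(y,s_i)$ and vanishes outside $U$. By \eqref{eq:KT}, $q_y=W\chi_y/\vartheta$ is a density. Apply \eqref{eq:hyp} to $f_y$ and $q_y$ and sum against $c_y$. By \eqref{eq:Pdot}, $\psi'|p|\leq8\psi'$ and $v\leq3^{1/N}\vartheta$, this yields
$$
\int_UN(a\psi)(R)\,(W/\vartheta)^{1/N}\sum c_y\chi_y^{1+1/N}\,d\mu\leq3^{1/N}\int_U\vartheta|\nabla F|\,d\nu-\int_U\dot P\,d\mu .
$$
We have $\sum c_y\chi_y^{1+1/N}\geq v-\eta(1+\xi)$, $v\vartheta^{-1/N}=\vartheta\,\Omega(R)^{1+1/N}$ and $\eta\vartheta^{-1/N}\leq\eta^\alpha$. Hence the left side is at least the right side of \eqref{eq:first} minus $C\eta^\alpha\int_U(1+\xi)\,d\mu$. For small $\eta$ we have $C\eta^\alpha\xi\leq-\eps\dot P$ by \eqref{eq:Pdot}. Comparing with \eqref{eq:first}, we conclude that $\int_U\vartheta\,d\mu\leq C\eta^\alpha$.

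Let $E=\{R>\max(s_{i-1},\delta)+4\eps\}\subset U$. At each point of $E$ some $\chi_y$ equals $1$, so $\int_E\vartheta^{-1}d\mu\leq\#Y$ by \eqref{eq:KT}. The Cauchy--Schwarz inequality gives $\mu(E)^2\leq C\eta^\alpha$.

\smallskip
{\it Conclusion.} Compare $R$ with constant functions. We have $\mathcal E(s_i)\geq\mathcal E(R)$ and $\mathcal L(R)\geq\mathcal L(s_{i-1})$. Therefore
\begin{multline*}
(1+\eps)\big(\mathcal L(s_i)-\mathcal L(s_{i-1})\big)+\Big(3^{1/N}\int|\nabla F|\,d\nu+\eps\Big)(s_i-s_{i-1})\\
\geq\int W^{1/N}\big(G(s_i)-G(\max(s_{i-1},\delta))-4\eps N\max a\big)\,d\mu-C\eta^{\alpha/2}.
\end{multline*}
Sum over $i$. We have $\mathcal L(s_0)\geq0$, and by Jensen's inequality
$$
\mathcal L(r)\leq\max_{x\geq0}\big((N+1)(\eta+\mu_0x)^{1/(N+1)}-x\big)\leq N\mu_0^{1/N}+\eta/\mu_0 .
$$
Let $\eta\to0$. Then let $\eps\to0$, so that $\psi\,\Omega^{1+1/N}\to\omega$ almost everywhere. Finally let $W$ increase to $Fw$.
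\end{proof}

Each subdivision point in Lemma \ref{lem:radius} costs a bounded factor in volume. We will see that few such points are needed, and deduce that for a universal constant $C_0\geq1$ and all $1\leq n\leq m$
\begin{equation}\tag{$H_n$}
\begin{gathered}
I\big(\rho,N,N,C_0^{-1}n^{-1/1000}\,V_n(\rho);\infty\big)\ \text{ holds in dimension $n$}\\
\text{for all }\rho>0,\text{ with }N=n+\min(k(\rho)+1,n).
\end{gathered}
\end{equation}
In the next two lemmas $n\leq m$ is larger than a universal constant $n_0$ which does not depend on $C_0$. We assume $(H_k)$ for all $k<n$, and we put $k_0=\lfloor\log^2n\rfloor$.

\begin{lemma}\label{lem:profile}
For each $s\in(0,r_n]$ an inequality $I(s,\kappa_s,N_s,A_s;s)$ holds in dimension $n$, where $n\leq N_s\leq n+k(s)$ and $\kappa_s\leq2n$. Setting $J_s(q)=\big(N_s(A_sq)^{1/N_s}-\kappa_s\big)/s$, it has the following properties.
\begin{itemize}
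\item[(i)] If $k(s)\leq k_0$, then $N_s=n$, $\kappa_s=\eps_n$ and $A_s=e^{-\eps_n}V_n(s)$ for a universal sequence $\eps_n\to0$. If $k(s)=0$, one can replace $\eps_n$ by $0$.
\item[(ii)] If $k(s)>k_0$, then $sJ_s(q)\geq n-k(s)+\log\big(n^{1/25}V_n(s)q/C_0\big)$ for all $q>0$.
\item[(iii)] The integers in $(k_0,n)$ can be divided into at most $3\cdot10^{-5}\log n$ blocks of consecutive integers with the following property. If $k(s)$ and $k'$ lie in the same block, $0\leq\log(s/R)\leq(\log n)^{-1/2}$ and $q\geq C_0n^{-1/25}/V_n(R)$, then $RJ_s(q)\geq n-k'+\frac1{20}\log n$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $k=k(s)$ and $d=n-k\geq1$, so that $s\leq r_{k+1}$. The case $k=0$ was noted after \eqref{eq:up}.

If $1\leq k\leq k_0$, apply \eqref{eq:up} with $\sigma=s$ to Lemma \ref{lem:part} with $\eps=1/n$ and $\delta=n^{-1/4}$. Then $\kappa\to0$ and $(1-\eps)^{2k^2}\to1$. For $\sigma'\leq\delta s$ and $i\leq k$ we have $\min(\sigma',\delta r_i)\geq\sigma'r_i/s$. So the integral in \eqref{eq:up} is at least $(1-o(1))V_n(s)$ times the probability that $1-|t|^2\leq\delta^2$, where $t$ is the projection to $\R^d$ of a uniform point of the unit ball of $\R^n$. This probability tends to $1$, as $1-|t|^2$ has mean $(k+2)/(n+2)$. This proves (i).

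Let now $k>k_0$. Choose $\rho\leq s$ and $\theta<1$, and let $N\in[k,2k]$ be the exponent in $(H_k)$ for this $\rho$. Put $C_1=C_0n^{1/1000}$. By scaling, $(H_k)$ gives $I(\sigma,\theta N,N,A(\sigma);\infty)$ for all $\sigma$, with $A(\sigma)=\min(\theta,\sigma/\rho)^NV_k(\rho)/C_1$. By \eqref{eq:up} we may take
$$
N_s=N+d,\qquad\kappa_s=\theta N,\qquad A_s=\theta^NV_k(\rho)\,b_d\,(s^2-\theta^2\rho^2)^{d/2}/C_1 .
$$
Put $\Lambda=d+N(1-\theta)+\log(C_1A_s/V_n(s))$. Since $N_sx^{1/N_s}\geq N_s+\log x$,
\begin{equation}\label{eq:logline}
sJ_s(q)\geq\Lambda+\log(V_n(s)q/C_1).
\end{equation}
Let $R=e^{-\tau}s$ and $q$ be as in (iii), so that $\log(V_n(R)q/C_1)\geq-\frac1{20}\log n$. Then
\begin{equation}\label{eq:two}
RJ_s(q)\geq e^{-\tau}\big(\Lambda-\tfrac1{20}\log n\big)\qquad\text{and}\qquad RJ_s(q)\geq\Lambda-\tfrac1{20}\log n-2k\tau .
\end{equation}
The first bound follows from \eqref{eq:logline}. For the second, use $RJ_s(q)\geq N_s-\theta N+\log(A_sq)-\tau N_s$ and $V_n(s)\geq e^{\tau d}V_n(R)$.

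It remains to choose $\rho$ and $\theta$. We have $V_n(s)=V_k(s)s^db_n/b_k$. Stirling's formula gives
$$
b_kb_d/b_n\geq c_1\,d^{-1/2}(n/k)^{k/2}(n/d)^{d/2}
$$
for a universal $c_1>0$. Fix $K=\exp(10^5)$, and then a sufficiently small universal $c\in(0,e^{-20K})$.

Suppose first that $d\leq cn$. Take $\rho=s$ and $1-\theta^2=\sqrt{d/n}$. Then $1-\theta+\log\theta\geq-(1-\theta)^2\geq-d/n$, and therefore
$$
\Lambda\geq-d+\log(c_1d^{-1/2})+\tfrac d4\log(n/d)\geq\tfrac d5\log(n/d).
$$
As $d\log(n/d)\geq\log n$, the first bound in \eqref{eq:two} gives $RJ_s(q)\geq\frac d{10}\log(n/d)\geq Kd+\frac1{20}\log n$. In this range we use blocks on which $d$ varies by a factor at most $K$.

Suppose next that $d>cn$. Take $\theta=(k/n)^{1/4}$ and $\rho=\theta s$. With $j=k(\rho)$ we have $V_k(\rho)\geq\theta^{k-j}V_k(s)$ and $N\leq k+j+1$. So $\theta^NV_k(\rho)\geq\theta\,(k/n)^{k/2}V_k(s)$, while $s^2-\theta^2\rho^2=s^2d/n$. Hence $C_1A_s/V_n(s)\geq c_1\theta d^{-1/2}\geq1/n$ and
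$$
\Lambda\geq n-k(k/n)^{1/4}-\log n .
$$
As $\log n=o(k)$, the second bound in \eqref{eq:two} gives $RJ_s(q)\geq n-k\big((k/n)^{1/4}+o(1)\big)+\frac1{20}\log n$. For $k\leq n/(2K)^4$ we can thus use blocks on which $k$ varies by a factor at most $K$. For larger $k$ we use a bounded number of blocks on which it varies by a factor at most $(1-c/8)^{-1}$.

Altogether there are at most $2\log n/\log K+O(1)$ blocks, which proves (iii). In both ranges $\Lambda\geq d+\frac1{20}\log n$, so (ii) follows from \eqref{eq:logline}.
\end{proof}

\begin{lemma}\label{lem:close}
Let $0<\rho\leq r_n$, $N=n+k(\rho)$ and $s_1=\min(\rho,r_{k_0+1})$. Then $I(\rho,N+1,N+1,A;\infty)$ holds in dimension $n$ with
$$
A=C_0^{-1}\,n^{-1/1000+\min(1,\log(\rho/s_1))/25}\;V_n(\rho).
$$
\end{lemma}

\begin{proof}
Subdivide $(s_1,\rho]$ at the points $s_1e^{j/\sqrt{\log n}}$, $j\geq1$, and at the points where $k(\cdot)$ changes block. This gives $s_1<\ldots<s_l=\rho$. Define
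$$
\eta_1=-1,\qquad\eta_i=\min\Big(\eta_{i-1}-16+\tfrac1{20}\log n\,\log(s_i/s_{i-1}),\ \tfrac1{25}\log n\Big).
$$
Let $j$ be the last index with $\eta_j=\frac1{25}\log n$, or $j=1$ if there is none. Then $l-j\leq\sqrt{\log n}\,\log(\rho/s_j)+3\cdot10^{-5}\log n+2$. For large $n$ it follows that
\begin{equation}\label{eq:eta}
\eta_l\geq\Big(\tfrac1{25}\min(1,\log(\rho/s_1))-\tfrac1{1000}\Big)\log n+\log(3e).
\end{equation}

Define a function $\Phi$ on $(0,\rho]$ as follows. Put $\Phi(s_i)=e^{\eta_i}V_n(s_i)/C_0$. On $(0,s_1]$ let $\Phi(R)$ be proportional to $R^D$ with $D=n$. On $(s_{i-1},s_i]$ with $i\geq2$, let it be proportional to $R^D$, where $D$ is chosen so that $\Phi(s_{i-1}^+)=e^{-16}\Phi(s_{i-1})$. On each of these intervals we have
$$
J_{s_i}(1/\Phi(R))\geq D/R .
$$
For $i=1$ this follows from Lemma \ref{lem:profile}(i). For $i\geq2$, let $k'$ be the least value of $k(\cdot)$ on the interval. As a function of $\log R$, $\log V_n$ is concave with slope $n-k(R)$. Hence $\Phi\leq n^{1/25}V_n/C_0$ and $0\leq D\leq n-k'+\frac1{20}\log n$, and Lemma \ref{lem:profile}(iii) applies.

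Put $\beta=(D/R+\kappa_{s_i}/s_i)/N_{s_i}\leq4/R$. The last inequality says that $(A_{s_i}/\Phi)^{1/N_{s_i}}\geq s_i\beta$. Since $N_{s_i}\leq N$, we get for all $q$
$$
J_{s_i}(q)\geq D/R+\beta N_{s_i}\big((\Phi q)^{1/N_{s_i}}-1\big)\geq D/R+\beta N\big((\Phi q)^{1/N}-1\big).
$$
So Lemma \ref{lem:radius} applies to any good weight, with
$$
a=\beta\,\Phi^{1/N},\qquad\kappa=N\beta-D/R\in[0,4N/R],\qquad\mu_0=1,\qquad\delta=s_0\in(0,s_1).
$$
Inside each interval $Na=\kappa\,\Phi^{1/N}+N(\Phi^{1/N})'$, and hence $(\omega\Phi^{1/N})'\leq(1+1/N)\,a\omega$. The jumps of $\omega\Phi^{1/N}$ are non-positive, because $8(N+1)/N^2\leq16/N$. Letting $s_0\to0$ we find $\int_0^\rho a\omega\geq(\Phi(\rho)/e)^{1/N}$, which is at least $(3A)^{1/N}$ by \eqref{eq:eta}. Thus, for every Lipschitz $F\geq0$ with $\int F\,d\nu=1$,
$$
N+\rho\int|\nabla F|\,d\nu\geq N\int(AFw)^{1/N}Fw\,d\|T\| .
$$
The lemma follows, since $N(AFw)^{1/N}Fw+q\geq(N+1)Fw\,(Aq)^{1/(N+1)}$.
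\end{proof}

We can now prove $(H_n)$. For $n\leq n_0$, use Lemma \ref{lem:part} with $\eps=1/8$ and $\delta=1/(300n)$, and choose $C_0$ accordingly. For $n>n_0$, Lemma \ref{lem:close} gives $(H_n)$ by induction, the case $\rho>r_n$ being a consequence of the case $\rho=r_n$.

From now on $n=m$, $r=r_m$, and $\nu$ is a good weight on $T=M$, given by Lemma \ref{lem:good}. Testing $(H_m)$ on $f=1$ and $q=1/\vol\,M$ gives $\vol\,M\geq C_0^{-1}m^{-1/1000}V_m(r)$. So the last sentence of Theorem \ref{th:cup} will follow from its main assertion.

Let $m$ be large and suppose for a contradiction that $\vol\,M<V_m(r)$. The same test in Lemma \ref{lem:close} shows that $\log(r/r_{k_0+1})<1/20$, as soon as $m^{1/1000}\geq C_0$. Put
$$
s_*=\max(r_1,e^{-1/20}r),\qquad\tau=r/s_*-1\in[0,0.052].
$$
Then $k(s_*)\leq k_0$. For $s\in(s_*,r]$ we have $k(s)\geq1$, so parts (i) and (ii) of Lemma \ref{lem:profile} give
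\begin{equation}\label{eq:spare}
sJ_s(q)\geq m-k(s)+0.9+\log(V_m(s)q).
\end{equation}
Write $\mu_y(s)=\nu(B(y,s))$. Testing Lemma \ref{lem:profile} on piecewise linear functions of $d_g(\cdot,y)$ shows that the lower left derivative of $\mu_y$ satisfies
\begin{equation}\label{eq:growth}
\mu_y'(s)\geq\int_{B(y,s)}J_{s'}(q)\,d\nu\qquad\text{for }s\leq s'\leq r\text{ and all densities }q.
\end{equation}
The last lemma takes us from the radius $r$ to the radius $s_*$ without paying for any subdivision point.

\begin{lemma}\label{lem:top}
If $\tau>0$, the norm of $y\mapsto\mu_y(s_*)$ in $L^{1/\tau}(\nu)$ is at most $\mu_0:=e^{-0.9\tau}V_m(s_*)/\vol\,M$.
\end{lemma}

\begin{proof}
For $s\in[s_*,r)$ put $p=s/(r-s)\geq1$, so that $sp'=p(p+1)$. Set
$$
Z=\int\mu_y^p\,d\nu(y),\qquad\mathcal N=\frac1p\log Z+\log\frac{\vol\,M}{V_m(s)} .
$$
Let $\E$ be the expectation for the probability measure $Z^{-1}\mu_y^{p-1}{\bf 1}_{d_g(x,y)<s}\,d\nu(x)\,d\nu(y)$, and put $S=p\,\E\log\mu_y-\log Z$. Since $(\mu_y^{p-1}-\mu_x^{p-1})(\log\mu_y-\log\mu_x)\geq0$, the symmetry of the distance gives $\E\log\mu_x\leq\E\log\mu_y$. We also have
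$$
\E\,\frac Z{w(x)\,\mu_x\,\mu_y^{p-1}}=\int\frac{d\nu}w\leq\vol\,M .
$$
By Jensen's inequality it follows that $\E\log w(x)\geq-\log\vol\,M-S$.

Now use \eqref{eq:spare} and \eqref{eq:growth} with $q=w\,{\bf 1}_{B(y,s)}/\mu_y$. As $s(\log V_m)'=m-k(s)$, Fatou's lemma gives for almost every $s$
\begin{align*}
s\mathcal N'&\geq\frac{sp'}{p^2}\,S+0.9+\log V_m(s)-\E\log\mu_y+\E\log w(x)\\
&\geq\Big(1+\frac1p\Big)S+0.9-\mathcal N-\frac Sp-S=0.9-\mathcal N .
\end{align*}
The integral $Z$ is non-decreasing in the radius and locally Lipschitz in the exponent. So $s\mathcal N$ is locally the sum of a non-decreasing function and a Lipschitz one, and we may integrate $(s\mathcal N)'\geq0.9$. Since $Z\leq1$, we have $\limsup_{s\to r}\mathcal N\leq0$. Hence $s_*\mathcal N(s_*)\leq-0.9\,(r-s_*)$, as required.
\end{proof}

We finish by applying Lemma \ref{lem:radius} on the single interval $[0,s_*]$. Let $\eps=0$ if $s_*=r_1$, and $\eps=\eps_m$ otherwise. By Lemma \ref{lem:profile}(i) we may take
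$$
N=m,\qquad F=1,\qquad a=\big(e^{-\eps}V_m(s_*)\big)^{1/m}/s_*,\qquad\kappa=\eps/s_*,
$$
so that $\omega\geq e^{-2\eps/m}$. By Jensen's inequality and $\int\log w\,d\nu\geq-\log\vol\,M$, any admissible $\delta$ and $\mu_0$ satisfy
\begin{equation}\label{eq:end}
\log\mu_0\geq\log\frac{V_m(s_*)}{\vol\,M}-3\eps+m\int\log(1-\delta/s_*)\,d\nu .
\end{equation}
If $\tau=0$, then $s_*=r_1=r$, and the choice $\delta=0$, $\mu_0=1$ contradicts $\vol\,M<V_m(r)$.

If $\tau>0$, take $\mu_0$ from Lemma \ref{lem:top}. Let $\delta(y)$ be the least $\delta\geq0$ with $\mu_y(s_*-\delta)\leq\mu_0$. This function is $1$-Lipschitz by the triangle inequality. Put $\Lambda(y)=\log^+(\mu_y(s_*)/\mu_0)$. Since $V_m(s_*)/\vol\,M\geq(1+\tau)^{-m}$, we have $\Lambda\leq(m+1)\tau$. For the same reason, \eqref{eq:growth} with $s'=s_*$ and $q=1/\vol\,M$ gives $\mu_y'\geq0.9\,m\,\mu_y/s_*$ on $(0,s_*]$. Hence
$$
\delta/s_*\leq\Lambda/(0.9\,m)\leq0.06\qquad\text{and}\qquad-m\log(1-\delta/s_*)\leq1.2\,\Lambda .
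$$
Since $\log^+x\leq\tau x^{1/\tau}/e$, Lemma \ref{lem:top} gives $\int\Lambda\,d\nu\leq\tau/e$. So \eqref{eq:end} yields
$$
0.9\,\tau\leq3\eps+0.45\,\tau .
$$
If $s_*=r_1$ this is false because $\eps=0$. Otherwise $\tau=e^{1/20}-1$, and it is false for large $m$ because $\eps_m\to0$. This contradiction proves Theorem \ref{th:cup}.

\end{document}
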